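\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Gv}{\check G}
\newcommand{\Bv}{\check B}
\newcommand{\Pv}{\check P}
\newcommand{\Tv}{\check T}
\newcommand{\Uv}{\check U}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\IW}{\mathcal{IW}}
\newcommand{\pD}{{}^pD}
\newcommand{\Repp}{\operatorname{Rep}^{\mathrm{pr}}}
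\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\IC}{\mathrm{IC}}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\title{A Parahoric Geometric Casselman--Shalika Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Betti geometric Casselman--Shalika equivalence describes Iwahori--Whittaker sheaves on the affine Grassmannian by representations of the dual group. We extend it to the partial affine flag variety of an arbitrary parabolic subgroup, over any noetherian coefficient ring of finite global dimension. The dual side becomes the category of equivariant coherent sheaves on the unipotent radical of the dual parabolic. No prime is inverted, and the geometric Casselman--Shalika formula is not used. As an application, we show that dominant line bundles on partial Springer resolutions have no higher cohomology in good characteristic.
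\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Geometric Satake and its Whittaker Model}

We fix a connected reductive group $G$ over $\C$, not a torus, and a coefficient ring $\kk$, assumed commutative, noetherian and of finite global dimension. Let $\Gv$ be the split dual group over $\kk$, and let $\Gr=\cL G/\cL^+G$. The geometric Satake equivalence \cite{MV} is a functor
\[\cS:\Rep(\Gv)\xrightarrow{\sim}P_{\cL^+G}(\Gr,\kk).\]

Convolution with a single object defines a second functor
\[\Phi:P_{\cL^+G}(\Gr,\kk)\to P_{\IW}(\Gr,\kk),\]
with values in Iwahori--Whittaker perverse sheaves. The geometric Casselman--Shalika equivalence states that $\Phi$ is an equivalence. This was proved for $D$-modules in \cite{ABBGM} and for \'etale sheaves in \cite{BGMRR}. For Betti sheaves, the Whittaker condition is replaced by the Kirillov model of Gaitsgory--Lysenko \cite{GL}. In that setting the equivalence is the main theorem of Sandvik \cite{Sa}, who assumes that some coweight $\zeta$ pairs to $1$ with every simple root. Cass--van den Hove--Scholbach \cite{CvdHS} proved an integral motivic version, and they dispense with $\zeta$ by shifting the Whittaker condition. Both proofs rest on the geometric Casselman--Shalika formula.

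\subsection{The Parahoric Casselman--Shalika Equivalence}

The affine Grassmannian is one member of a family. Let $P\subset G$ be a parabolic subgroup containing a fixed Borel subgroup $B$, and let $\Fl_P$ be the quotient of $\cL G$ by the preimage of $P$ in $\cL^+G$. Let $\Pv\subset\Gv$ be the dual parabolic. It acts by conjugation on its unipotent radical $\Uv_P$. Our main theorem covers the whole family.

\begin{theorem}\label{thm:intro}
For every $G$, $P$ and $\kk$ as above, there is an equivalence
\[D^b\Coh^{\Pv}(\Uv_P)\xrightarrow{\sim}D^b_{\IW}(\Fl_P,\kk).\]
For $P=G$ it is $t$-exact, and its restriction to $\Rep(\Gv)$ is $\Phi\circ\cS$.
\end{theorem}

If $\zeta$ does not exist, the Whittaker condition is shifted as in \cite{CvdHS}; see \S\ref{ss:general}. The equivalences are compatible with pullback and pushforward along $\Fl_B\to\Fl_P$ (Theorem \ref{thm:main}).

The case $P=G$ is the theorem of \cite{Sa}. The case $P=B$ is due to Arkhipov--Bezrukavnikov \cite{AB} in characteristic $0$, and to Bezrukavnikov--Riche \cite{BR} in characteristic above roughly the Coxeter number. Dhillon--Taylor \cite{DT} prove a universal monodromic form of it over $\Z$, in another Betti model of Whittaker sheaves. At these two ends we claim only a new proof.

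The new cases are $B\subsetneq P\subsetneq G$. They were known over fields of characteristic $0$, by work of Chen--Dhillon \cite{CD}; see also the appendix of \cite{Pr}. Modular parabolic variants are left to future work in \cite[\S1.2]{BR}, and we know of no earlier proof over $\Z$ or over a field of positive characteristic.

The proof has three parts.
\begin{enumerate}
\item We construct a functor for $P=B$ from Gaitsgory's central sheaves. This is the construction of \cite{AB}, arranged to work over $\kk$.
\item We prove that it is fully faithful, by an induction on weights modeled on Demazure's proof of Bott's theorem \cite{De}. As in \cite{DT}, the essential point is a computation in rank one. Ours is different: it shows that a certain scalar is a unit, by means of loop rotation equivariance. Neither the regular quotient nor the tilting property of central sheaves \cite{AB,Ta} is needed.
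\item We descend to $\Fl_P$ inside the abelian category of perverse sheaves. On the dual side we use the correspondence between Springer resolutions that appears in \cite{ACR,CD}.
\end{enumerate}

The new cases have a consequence that does not mention constructible sheaves.

\begin{theorem}\label{thm:van}
Let $\Gv$ be semisimple and simply connected over an algebraically closed field of good characteristic. For every parabolic $\Pv$ and every dominant character $\lambda$ of $\Pv$,
\[H^i(\Gv\times^{\Pv}\operatorname{Lie}\Uv_P,\cO(\lambda))=0\qquad\text{for }i>0,\]
and the $\Gv$-module $H^0$ has a good filtration.
\end{theorem}

In characteristic $0$ this is due to Broer \cite{Br}. In good characteristic, Kumar--Lauritzen--Thomsen \cite{KLT} proved it for the Borel subgroup, and proved the vanishing for ample $\lambda$. Our proof uses their Borel case. We are not aware of an earlier proof in general.

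\begin{remark}
We give no dual description for non-split groups over $\C(\!(z)\!)$, or for general parahorics not contained in $\cL^+G$.
\end{remark}

\section{Affine Flag Varieties}

\subsection{Notation}

Choose a maximal torus $T\subset B$, and call the roots of $B$ positive. Put $\Lambda=X_*(T)$, with dominant cone $\Lambda^+$ and dominance order $\preceq$. Let $\Sigma\subset\Lambda$ be the set of simple coroots. For $\alpha\in\Sigma$, we write $\alpha^\vee$ for the corresponding root and $s_\alpha$ for the reflection. Until \S\ref{ss:general} we assume given $\zeta\in\Lambda$ with $\langle\zeta,\alpha^\vee\rangle=1$ for all $\alpha\in\Sigma$.

Let $W_f$ be the Weyl group, with longest element $w_0$. Fix a norm on $\Lambda$ coming from a $W_f$-invariant, positive definite, integral quadratic form. Let $W=W_f\ltimes\Lambda$, with length function $\ell$, and let $t_\lambda\in W$ be the class of $z^\lambda$. The length of $t_\lambda$ depends only on $W_f\lambda$. For dominant $\lambda$ it is $\langle\lambda,2\rho\rangle$, and $t_\lambda$ is minimal in $t_\lambda W_f$. For strictly dominant $\lambda$, it is also maximal in $W_ft_\lambda$.

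For a parabolic $P\supset B$ with Levi factor $L$, let $\Sigma_P$ and $W_P$ be the simple coroots and the Weyl group of $L$. Let $\gamma_P$ be the sum of the positive coroots of $L$, and put $\zeta_P=\zeta-\gamma_P$. Then $\langle\zeta_P,\alpha^\vee\rangle=-1$ for $\alpha\in\Sigma_P$. We write $P_\alpha$ when $\Sigma_P=\{\alpha\}$, and shorten the subscript $P_\alpha$ to $\alpha$.

For a group scheme $H$ over $\kk$, let $\Rep(H)$ be the category of representations on finitely generated $\kk$-modules, and $\Repp(H)$ the subcategory of those projective over $\kk$. Derived categories are stable $\infty$-categories, and ``generate'' means generate as a thick subcategory. We use the following universal property \cite[\S7.4]{BCKW}.

\begin{itemize}
\item[(U)] For an exact category $\mathsf E$ and a stable category $\mathsf D$, restriction identifies exact functors $D^b(\mathsf E)\to\mathsf D$ with additive functors $\mathsf E\to\mathsf D$ that take short exact sequences to cofiber sequences.
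\end{itemize}

\subsection{Constructible Sheaves}\label{ss:constr}

Sheaves are taken in the analytic topology, with coefficients in $\kk$. For the standard facts in this subsection, see \cite{Ac,AR}.

Let $I\subset\cL^+G$ be the preimage of $B$. For a parahoric $Q\supset I$, with Weyl group $W_Q$, put $\Fl_Q=\cL G/Q$ and $d_Q=\dim Q/I$. We regard a parabolic $P$ as a parahoric by taking its preimage. Thus $\Fl_G=\Gr$, and we write $\Fl=\Fl_B$.

Let $\pi_Q:\Fl\to\Fl_Q$ be the projection. The functor $\pi_{Q*}$ has perverse amplitude $[-d_Q,d_Q]$. The functor $\pi_Q^\dagger=\pi_Q^*[d_Q]$ is $t$-exact and conservative, with left adjoint $\pi_{Q\dagger}=\pi_{Q*}[d_Q]$. Since $Q/I$ is simply connected,
\begin{equation}\label{eq:unit}
\operatorname{Cone}(\cG\to\pi_{Q*}\pi_Q^*\cG)\in\pD^{\geq2}\qquad\text{for $\cG$ perverse.}
\end{equation}
Hence $\pi_Q^\dagger$ is fully faithful on perverse sheaves, and its image is closed under kernels, cokernels and extensions. Call an equivariant complex on $\Fl$ \emph{$P$-smooth} if all its perverse cohomology sheaves lie in the image of $\pi_P^\dagger$. These complexes form a thick subcategory.

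\begin{lemma}\label{lem:smooth}
A complex that is $P_\alpha$-smooth for all $\alpha\in\Sigma_P$ is $P$-smooth.
\end{lemma}
\begin{proof}
A complex is $P$-smooth if and only if its ordinary cohomology sheaves are locally constant on the fibers of $\pi_P$. Indeed, the latter condition holds for pullbacks and passes to cones. Conversely, a sheaf that is locally constant on the fibers is constant on them, so it is a pullback by proper base change.

Now consider a constructible sheaf on $P/B$ that is pulled back from $P/P_\alpha$ for each $\alpha\in\Sigma_P$. The largest open set on which it is locally constant is nonempty, and is a union of fibers of each map $P/B\to P/P_\alpha$. This set is everything, since $B$ and the $P_\alpha$ generate $P$.
\end{proof}

Let $\Delta_w,\nabla_w\in P_I(\Fl)$ be the $!$- and $*$-extensions of $\kk[\ell(w)]$ from $\Fl^w=IwI/I$. Put $\delta=\Delta_e$. For a simple reflection $s$, let $\IC_s$ be the constant perverse sheaf on $\overline{\Fl^s}$. Convolution has the following properties.
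\begin{itemize}
\item[(C1)] If $\ell(xy)=\ell(x)+\ell(y)$, then $\Delta_x\star\Delta_y\cong\Delta_{xy}$ and $\nabla_x\star\nabla_y\cong\nabla_{xy}$. The object $\Delta_w$ is invertible, with inverse $\nabla_{w^{-1}}$.
\item[(C2)] There are short exact sequences $\delta\to\Delta_s\to\IC_s$ and $\IC_s\to\nabla_s\to\delta$. Thus $w\mapsto[\Delta_w]=[\nabla_w]$ is multiplicative in the Grothendieck ring.
\item[(C3)] On $D^b_I(\Fl_Q)$, the functor $\Delta_w\star(-)$ is left $t$-exact and $\nabla_w\star(-)$ is right $t$-exact.
\item[(C4)] We have $\pi_Q^*\pi_{Q*}\cF\cong\cF\star\kk_{Q/I}$.
\end{itemize}

\subsection{Central Sheaves}

The Wakimoto sheaves $J_\lambda$, for $\lambda\in\Lambda$, come with associative isomorphisms $J_\lambda\star J_\mu\cong J_{\lambda+\mu}$, and $J_\lambda=\nabla_{t_\lambda}$ for $\lambda$ dominant. For a finitely generated $\kk$-module $M$, the complex $J_\lambda(M)=J_\lambda\otimes^LM$ is perverse. One has $\Hom(J_\lambda(M),J_\mu(M')[n])=0$ unless $\mu\preceq\lambda$.

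Refine $\preceq$ to a total order compatible with addition. Let $\cW\subset P_I(\Fl)$ consist of the objects with a finite increasing $\Lambda$-filtration whose $\lambda$-th subquotient is $J_\lambda(M_\lambda)$, with $M_\lambda$ projective. This filtration is unique and functorial, and $\cW$ is closed under convolution. Taking $\bigoplus M_\lambda$ gives a monoidal functor $\gr:\cW\to\Repp(\Tv)$.

These facts and the next theorem are due to Gaitsgory \cite{Ga} and Arkhipov--Bezrukavnikov \cite{AB}. For our coefficients they are proved in \cite[Chapters 2--4]{AR}.

\begin{theorem}\label{thm:Z}
There is an exact $\kk$-linear monoidal functor $Z:\Repp(\Gv)\to\cW$ with the following properties.
\begin{enumerate}
\item We have $\pi_{G*}\circ Z\cong\cS$. If $\kk$ is a field, then $Z(V)\star(-)$ is $t$-exact.
\item $Z$ lifts to a braided monoidal functor to the Drinfeld center of the homotopy category of $D^b_I(\Fl)$. In particular, there are isomorphisms $\sigma_{V,\cF}:Z(V)\star\cF\to\cF\star Z(V)$, natural and multiplicative in both variables, and $\sigma_{V,Z(V')}$ is the image of the flip $V\otimes V'\to V'\otimes V$.
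\item $\gr\circ Z$ is monoidally isomorphic to restriction from $\Gv$ to $\Tv$.
\end{enumerate}
\end{theorem}

Here $\sigma$ includes the usual sign change on pairs of odd components, as does the commutativity constraint of the Satake category. Some sources define $J_\lambda$ using the opposite chamber; conjugation by $\nabla_{w_0}$ exchanges the two conventions.

\subsection{Loop Rotation}

Put $\hat I=I\rtimes\G_m$, where $\G_m$ acts by loop rotation. Every object $\cF$ of $D^b_I(\Fl)$ has a monodromy automorphism $\theta_\cF$ for this action. To define it, let $\C$ act through the exponential. The forgetful functor $D^b_{I\rtimes\C}(\Fl)\to D^b_I(\Fl)$ is fully faithful because $\C$ is contractible. It is essentially surjective because the cells are stable under rotation. Then $\theta$ is the action of $2\pi i\in\C$.

The automorphism $\theta$ is natural and commutes with extension of scalars. The convolution diagram is equivariant for simultaneous rotation, so $\theta_{\cF\star\cG}=\theta_\cF\star\theta_\cG$. A perverse sheaf is $\hat I$-equivariant exactly when its monodromy is trivial. In particular $\theta_{J_\lambda}=1$, and so $\gr\theta=1$ on $\cW$.

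\begin{lemma}\label{lem:rankone}
Let $\alpha\in\Sigma$, $s=s_\alpha$ and $y=st_\zeta$.
\begin{enumerate}
\item If $\langle\nu,\alpha^\vee\rangle=0$, then $J_\nu\star\IC_s\cong\IC_s\star J_\nu$.
\item We have $J_\zeta\cong\nabla_s\star\nabla_y$ and $J_{\zeta-\alpha}\cong\nabla_y\star\Delta_s$.
\item In $D^b_{\hat I}(\Fl)$ we have $\Hom(J_\zeta,J_{\zeta-\alpha}[1])=0$. The module $\Hom(J_\zeta,J_{\zeta-\alpha})$ is freely generated by the composition
\[c:\nabla_s\star\nabla_y\to\nabla_y\to\nabla_y\star\Delta_s\]
of the maps induced by \textup{(C2)}.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (1) and (2) are forms of the Bernstein relations. In (1), $\nu$ is a difference of two dominant coweights orthogonal to $\alpha^\vee$, so we may assume it is dominant. Then $st_\nu=t_\nu s>t_\nu$, and both sides are the $*$-extension of the constant perverse sheaf on $\Fl^{t_\nu}\cup\Fl^{st_\nu}$.

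For (2), note that $\ell(y)=\ell(t_\zeta)-1$, which gives the first formula. The coweight $2\zeta-\alpha$ is dominant, and $t_{2\zeta-\alpha}=y^2$ has length $2\ell(y)$. Hence $J_{\zeta-\alpha}\cong\nabla_y\star\nabla_y\star J_\zeta^{-1}\cong\nabla_y\star\Delta_s$.

For (3), the elements $sy=t_\zeta$ and $ys=t_{\zeta-\alpha}$ are distinct of length $\ell(y)+1$, and $sys$ has length $\ell(y)+2$. By (2), which also holds $\hat I$-equivariantly,
\[R\Hom_{\hat I}(J_\zeta,J_{\zeta-\alpha})\cong R\Hom_{\hat I}(\nabla_{sys},\nabla_y).\]
The smooth variety $P_\alpha yP_\alpha/I$ is the union of the cells of $y,sy,ys,sys$. Multiplication identifies it with $P_\alpha\times^IIyI\times^IP_\alpha/I$. So the complement of its open cell consists of two smooth divisors meeting transversally along $\Fl^y$.

The torus $\hat T=T\times\G_m$ acts on the two normal lines at the point $y$ by $-\alpha^\vee$ and $-y(\alpha^\vee)=\alpha^\vee\pm\hbar$, where $\hbar$ is the projection to $\G_m$. The stalk of $\nabla_{sys}[-\ell(y)-2]$ at $y$ is therefore the tensor product of the cones of the two Euler classes $\kk[-2]\to\kk$. The pair $(\alpha^\vee,\hbar)$ extends to a basis of $X^*(\hat T)$, because $\langle\zeta,\alpha^\vee\rangle=1$. It is thus a regular sequence, and
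\[\Hom^\bullet_{\hat I}(\nabla_{sys},\nabla_y)\cong H^\bullet_{\hat T}(\mathrm{pt},\kk)/(\alpha^\vee,\hbar).\]
This is $\kk$ in degree $0$ and vanishes in degree $1$.

Finally, $\IC_s\star\nabla_y$ and $\nabla_y\star\IC_s$ are perverse, since $sy>y$ and $ys>y$. So $c$ is a surjection onto $\nabla_y$ followed by an injection. It is then nonzero over every residue field of $\kk$, and hence a generator.
\end{proof}

\section{Iwahori--Whittaker Sheaves}

\subsection{The Kirillov Model}\label{ss:kir}

Let $I_u$ be the pro-unipotent radical of $I$. Let $\chi:I_u\to\G_a$ be the sum of the simple root coordinates at $z=0$, and let $K_\chi$ be its kernel. The group $\G_m$ acts through $\zeta$. We define
\[\cD_Q=D^b_{\IW}(\Fl_Q,\kk)\subset D^b_{K_\chi\rtimes\G_m}(\Fl_Q,\kk)\]
to be the kernel of $!$-averaging to $I_u\rtimes\G_m$. The same definition applies to any locally closed union of cells.

This is the $!$-Kirillov model of \cite[\S3]{Sa}, where it is shown to be equivalent to the $*$-model. By \cite[\S\S3.1, 3.4, 4.2]{Sa}, it is stable under perverse truncation, under equivariant $*$-pullback and $!$-pushforward, and under right convolution. The Kirillov category of $\mathbb A^1$ is $t$-exactly equivalent to the bounded derived category of finitely generated $\kk$-modules. Its generator is $u_*\kk[1]$, where $u:\G_m\hookrightarrow\mathbb A^1$ \cite[\S3.2]{Sa}.

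Each cell of $\Fl_Q$ is isomorphic to $\Fl^w$ under $\pi_Q$, where $w$ is minimal in $wW_Q$. Call the cell \emph{relevant} if $\chi$ vanishes on the stabilizer of $w$ in $I_u$. This happens exactly when $w$ is maximal in $W_fw$.

On an irrelevant cell $K_\chi$ acts transitively. Every equivariant complex is then $I_u\rtimes\G_m$-equivariant, so the Kirillov category is zero. On a relevant cell, $\chi$ descends to a map $\chi_w:\Fl^w\to\mathbb A^1$ whose fibers are the $K_\chi$-orbits. The stabilizers are pro-unipotent, so $\chi_w^*$ is an equivalence of Kirillov categories.

One consequence will be used twice. Over a field, the restriction of a perverse object of $\cD_Q$ to a cell that is open in its support has nonzero class in the Grothendieck group.

\subsection{Standard Objects}

For $w$ maximal in $W_fw$, let $\Delta_w^{\IW}\in\cD_B$ be the $!$-extension of $\chi_w^*u_*\kk[\ell(w)]$. It is perverse. Put $\Xi=\Delta^{\IW}_{w_0}$, which is supported on $G/B$.

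\begin{lemma}\label{lem:Xi}\leavevmode
\begin{enumerate}
\item For $\alpha\in\Sigma$, we have $\Xi\star\IC_{s_\alpha}=0$, and $R\Hom(\Xi,\cF)=0$ for every $P_\alpha$-smooth $\cF$.
\item The objects $\Xi\star\Delta_x$ and $\Xi\star\nabla_x$ depend only on $W_fx$. The first is $\Delta_w^{\IW}$, where $w$ is maximal in $W_fx$. The objects $\pi_{Q*}(\Xi\star\Delta_x)$ generate $\cD_Q$.
\item The functor $\Xi\star(-):D^b_I(\Fl_Q)\to\cD_Q$ is $t$-exact.
\item For $\lambda\in\Lambda^+$, the complex $R\Hom(\Xi,\Xi\star J_\lambda)$ is $\kk$ if $\lambda=0$, and $0$ otherwise.
\item For every parabolic $P$, all $\mu\in\Lambda$ and all finitely generated $\kk$-modules $M$, we have $\pi_{P*}(\Xi\star J_\mu(M))\in\pD^{\geq0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) No cell of $G/P_\alpha$ is relevant, so $\pi_{\alpha*}\Xi=0$. Now use (C4) and adjunction.

(2) The first claim follows from (1), (C1) and (C2). If $x$ is minimal in $W_fx$, multiplication identifies $\Fl^{w_0}\tilde\times\Fl^x$ with $\Fl^{w_0x}$, compatibly with $\chi$. This gives the second claim. The third follows by induction on the support.

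(3) The category $\pD^{\leq0}_I(\Fl)$ is built by extensions from the objects $\Delta_x\otimes^LM[n]$ with $n\geq0$. So (2) gives right $t$-exactness on $\Fl$. Next, $u_*\kk[1]$ is an extension of constant perverse sheaves on $\mathbb A^1$ and on a point, so external product with it is $t$-exact. The map $\Fl^{w_0}\tilde\times\Fl\to\Fl$ is affine, and Artin's theorem gives left $t$-exactness. The case of $\Fl_Q$ follows by applying $\pi_Q^\dagger$.

(4) The complex equals $R\Hom(\Xi\star\Delta_{t_{-\lambda}},\Xi)$. If $\lambda\neq0$, the first argument is a $!$-extension from a cell disjoint from $G/B$. If $\lambda=0$, the computation takes place on $\mathbb A^1$.

(5) Write $\mu=\nu-\lambda$ with $\lambda,\nu$ dominant. Since $t_\nu$ is minimal in $t_\nu W_P$, the complex $\pi_{P*}J_\nu(M)$ is the $*$-extension of a perverse sheaf on a cell. Convolve it on the left with $\Delta_{t_{-\lambda}}$ and then with $\Xi$, and use (C3) and (3).
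\end{proof}

\begin{lemma}\label{lem:clean}
Let $w$ be minimal in $wW_Q$. Suppose that its cell in $\Fl_Q$ is relevant, and is the only relevant cell in its closure. Then $\pi_{Q*}(\Xi\star\Delta_w)\cong\pi_{Q*}(\Xi\star\nabla_w)$.
\end{lemma}
\begin{proof}
Write $w=w_0x$. The cone of $\Xi\star\Delta_x\to\Xi\star\nabla_x$ is supported on the boundary of $\Fl^w$. Its pushforward is supported on irrelevant cells, so it vanishes.
\end{proof}

The relevant cells of $\Gr$ are those of the $t_\lambda$ with $\lambda\in\zeta+\Lambda^+$, and $\zeta$ is minimal in this set. The lemma therefore gives
\begin{equation}\label{eq:clean}
\Delta^{\IW}_\zeta:=\pi_{G*}(\Xi\star\Delta_{t_\zeta})\cong\pi_{G*}(\Xi\star J_\zeta).
\end{equation}
The functor $\Phi$ of \cite{Sa} is convolution over $\cL^+G$ with $\Delta_\zeta^{\IW}$. By \eqref{eq:clean}, $\Phi(\cF)\cong\Xi\star\Delta_{t_\zeta}\star\cF\cong\Xi\star\nabla_{t_\zeta}\star\cF$. So $\Phi$ is $t$-exact, by (C3) and Lemma \ref{lem:Xi}(3).

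\section{Coherent Sheaves}

\subsection{Generators}\label{ss:gen}

We take $\Bv=\Tv\Uv$ to be the negative Borel subgroup of $\Gv$, and $\Pv\supset\Bv$. Put $\cC_P=D^b\Coh^{\Pv}(\Uv_P)$, and let $\Vect_P$ be the exact category of equivariant vector bundles on $\Uv_P$. We write $\cO$ for the structure sheaf and $\cO(\lambda)=\cO\otimes\kk_\lambda$. See \cite{Ja} for the standard facts on induction used below.

Every object of $\Rep(\Gv)$ is a quotient of an object of $\Repp(\Gv)$ \cite{Th}, and $\Gv/\Pv$ has an equivariant ample line bundle. Hence every object of $\Rep(\Pv)$ is a quotient of some $V\otimes\kk_\nu$, with $V\in\Repp(\Gv)$ and $\nu$ a character of $\Pv$. Likewise every equivariant coherent sheaf on $\Uv_P$ is a quotient of some $\cO\otimes V\otimes\kk_\nu$. As $\cO(\Uv_P)$ has finite global dimension, $\cC_P=D^b(\Vect_P)$.

\begin{lemma}\label{lem:gen}\leavevmode
\begin{enumerate}
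\item The objects $\cO\otimes M$ with $M\in\Repp(\Pv)$ generate $\cC_P$. The line bundles $\cO(\lambda)$ generate $\cC_B$.
\item For $\lambda\in\Lambda^+$, the complex $R\Hom_{\cC_B}(\cO,\cO(\lambda))$ is $\kk$ if $\lambda=0$, and $0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A suitable central cocharacter of the Levi factor of $\Pv$ grades $\cO(\Uv_P)$ nonnegatively, with $\kk$ in degree $0$. The lowest graded piece $M$ of a vector bundle is a $\Pv$-submodule. By the graded Nakayama lemma, $M$ is projective and $\cO\otimes M$ is a subbundle. Now induct. For $P=B$, filter $M$ by weights.

(2) The complex is computed by the $\Tv$-invariants in the normalized Hochschild complex of $\Uv$ with coefficients in $\cO(\Uv)\otimes\kk_\lambda$. All weights of that complex are $\succeq\lambda$, and the weight $\lambda$ occurs only once, in degree $0$. A dominant $\lambda$ with $\lambda\preceq0$ is zero.
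\end{proof}

\subsection{Change of Parabolic}\label{ss:change}

Let $\cN_P\subset D^b\Rep(\Bv)$ be generated by the restrictions of the objects of $\Repp(\Pv_\alpha)$, for $\alpha\in\Sigma_P$. It is stable under tensoring with $\Repp(\Pv)$. For any $\Pv_\alpha$-module $N$, we have
\begin{equation}\label{eq:minusone}
R\Ind_{\Bv}^{\Pv_\alpha}(N\otimes\kk_\mu)=0\qquad\text{if }\langle\mu,\alpha^\vee\rangle=-1.
\end{equation}
If $\langle\mu,\alpha^\vee\rangle=1-n$ with $n\geq1$, there is a $\Pv_\alpha$-module, free of rank $n$, with weights $\mu,\mu+\alpha,\dots,\mu+(n-1)\alpha$. We take the one induced from its highest weight, and denote it by $N_\alpha(\mu)$.

\begin{lemma}\label{lem:dem}
There is a morphism $\kk_\zeta[-d_P]\to\kk_{\zeta_P}$ with cone in $\cN_P$. The category $D^b\Rep(\Bv)$ is generated by $\cN_P$ and the objects $\kk_{\zeta_P}\otimes M$ with $M\in\Repp(\Pv)$.
\end{lemma}
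\begin{proof}
We first show that $\cN_P$ and the objects $\kk_\zeta\otimes M$ generate every $\kk_{\zeta+\mu}$, by induction on the norm of $\mu$. If $\langle\mu,\alpha^\vee\rangle<0$ for some $\alpha\in\Sigma_P$, use $N_\alpha(\zeta+\mu)$. Its other weights are of the form $\zeta+\mu'$ with $\mu'$ shorter than $\mu$. Otherwise use $\kk_\zeta\otimes\Ind_{\Bv}^{\Pv}\kk_\mu$. Its other weights are of the form $\zeta+\mu'$, where $\mu'$ is either shorter, or of the same norm and covered by the first case.

It follows that the counit $\kk_\zeta\otimes R\Ind_{\Bv}^{\Pv}(\kk_{-\zeta}\otimes X)\to X$ has cone in $\cN_P$ for every $X$. Indeed, it is an isomorphism for $X=\kk_\zeta\otimes M$, and its source vanishes for $X\in\cN_P$ by \eqref{eq:minusone}. Take $X=\kk_{\zeta_P}$ and use $R\Ind_{\Bv}^{\Pv}\kk_{-\gamma_P}=\kk[-d_P]$. This gives the first claim, and the second follows.
\end{proof}

Consider the maps of quotient stacks
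\[\Uv/\Bv\xleftarrow{\ i\ }\Uv_P/\Bv\xrightarrow{\ p\ }\Uv_P/\Pv,\]
and define $j_P:\cC_P\to\cC_B$ by $j_P(\cM)=i_*(p^*\cM\otimes\kk_{\zeta_P})$. This functor is exact on coherent sheaves. The functor $p^*$ is fully faithful, and has the left adjoint $p_!=(p_*(-)^\vee)^\vee$. So $j_P$ has the left adjoint $j_P^L=p_!(i^*(-)\otimes\kk_{-\zeta_P})$. By \eqref{eq:minusone} and full faithfulness of $p^*$,
\begin{equation}\label{eq:jL}
j_P^L(\cO\otimes N)=0\quad(N\in\cN_P),\qquad j_P^L(\cO(\zeta_P)\otimes M)\cong\cO\otimes M\quad(M\in\Repp(\Pv)).
\end{equation}
In the second case, the unit $\cO(\zeta_P)\otimes M\to j_P(\cO\otimes M)$ is the surjection given by restriction of functions.

\subsection{The Arkhipov--Bezrukavnikov Functor}

Each $\cM\in\Vect_B$ has a tautological automorphism $\tau_\cM$, which acts on the fiber at $g\in\Uv$ by $g$. The following construction adapts that of \cite{AB}.

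\begin{proposition}\label{prop:F}
There is an exact $\kk$-linear functor $F:\Vect_B\to\cW$ such that:
\begin{enumerate}
\item $F(\cO)=\delta$, and $F(\cM\otimes V\otimes\kk_\lambda)\cong F(\cM)\star Z(V)\star J_\lambda$, naturally in $\cM$ and $V\in\Repp(\Gv)$;
\item $\gr F(\cM)$ is naturally the fiber of $\cM$ at $1$;
\item $F(\tau_\cM)=\theta_{F(\cM)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1. Representations of $H=\Gv\times\Tv$.} The rule $V\otimes\kk_\lambda\mapsto Z(V)\star J_\lambda$ defines an exact functor $\Psi:\Repp(H)\to\cW$, which $\sigma$ makes monoidal. For $V\in\Repp(\Gv)$ and $E\in\Repp(H)$, it takes the flip $V\otimes E\to E\otimes V$ to $\sigma_{V,\Psi(E)}$. Naturality of $\sigma$ then gives, for \emph{any} morphism $\phi:\Psi(E)\to\delta$,
\begin{equation}\label{eq:flip}
(\phi\star1)\circ\Psi(\mathrm{flip})=1\star\phi.
\end{equation}

For dominant $\lambda$, put $V_\lambda=\Ind_{\Bv}^{\Gv}\kk_\lambda$. Let $b_\lambda:Z(V_\lambda)\to J_\lambda$ be the projection to the top subquotient, normalized so that $\gr b_\lambda$ is evaluation at $1$. A morphism to $J_\lambda$ from an object whose filtration ends at $\lambda$ is determined by its image under $\gr$. Hence
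\begin{equation}\label{eq:plucker}
b_\mu\star b_\lambda=b_{\mu+\lambda}\circ Z(\mathrm{mult}).
\end{equation}

By Theorem \ref{thm:Z}, $\gr\sigma_{V,Z(V_\lambda)}$ is the flip. By naturality with respect to $b_\lambda$, so is $\gr\sigma_{V,J_\lambda}$ for dominant $\lambda$. By multiplicativity the same holds for all $\lambda$. Thus $\gr\circ\Psi$ is monoidally isomorphic to restriction to the diagonal $\Tv\subset H$.

\emph{Step 2. A multiplicative functional.} Put
\[R=\cO(\Gv/\Uv)=\bigoplus_{\lambda\in\Lambda^+}V_\lambda\otimes\kk_{-\lambda},\qquad A=\cO(\Gv)\otimes R,\]
with $\Gv$ acting on itself by conjugation. The $H$-algebra $A$ is finitely generated, and is a filtered union of objects of $\Repp(H)$. Using presentations, extend $\Psi$ to a colimit-preserving functor from all $H$-modules to ind-objects of $P_I(\Fl)$.

For $\phi:Z(V)\to\Psi(E)$, write $\langle\phi\rangle=\Psi(\mathrm{ev})\circ(\phi\star1):\Psi(V\otimes E^*)\to\delta$. Via matrix coefficients, $\cO(\Gv)$ is the coend of $V\otimes V^*$ over $\Repp(\Gv)$. Since $\theta$ is natural, the maps $\langle\theta_{Z(V)}\rangle$ define $\epsilon_1:\Psi(\cO(\Gv))\to\delta$. The maps $\langle b_\lambda\rangle$ define $\epsilon_2:\Psi(R)\to\delta$.

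Given a second map $\phi':Z(V')\to\Psi(E')$, move $V'$ to the far left in $V\otimes E^*\otimes V'\otimes E'^*$. By \eqref{eq:flip}, this turns $\langle\phi\rangle\star\langle\phi'\rangle$ into $\langle\phi'\star\phi\rangle$. So $\epsilon_1$ is multiplicative because $\theta$ is monoidal, and $\epsilon_2$ is multiplicative by \eqref{eq:plucker}. Applying \eqref{eq:flip} to $\epsilon_2$ shows that
\[\epsilon=\epsilon_1\star\epsilon_2:\Psi(A)\to\delta\]
is multiplicative too. It is unital, and $\gr\epsilon$ is evaluation at the point $o=(1,\Uv)$.

\emph{Step 3. Modules over $A$.} The maps $\epsilon\star1:\Psi(A\otimes E)\to\Psi(E)$ extend to a natural transformation $\epsilon_M:\Psi(A\otimes M)\to\Psi(M)$ on all $H$-modules. For an equivariant $A$-module $M$, set
\[F(M)=\operatorname{coker}\big(\Psi(\mathrm{act})-\epsilon_M:\Psi(A\otimes M)\to\Psi(M)\big).\]
This functor is right exact. For $E\in\Repp(H)$, the map $\epsilon_E$ exhibits $\Psi(E)$ as a split coequalizer, so $F(A\otimes E)=\Psi(E)$. A morphism $f:A\otimes E\to A\otimes E'$ goes to $\epsilon_{E'}\circ\Psi(f|_E)$. In particular,
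\begin{equation}\label{eq:free}
\gr F(f)=f|_o,\qquad F(f\otimes1_{E''})=F(f)\star1_{\Psi(E'')}.
\end{equation}
By construction, the tautological automorphism $\tau$ of $A\otimes V$ goes to $\theta_{Z(V)}$. The tautological map $\mathsf b_\lambda:A\otimes V_\lambda\to A\otimes\kk_\lambda$ goes to $b_\lambda$.

Let $\bar A$ be the quotient of $A$ by the matrix entries of all the maps $\mathsf b_\lambda\circ(\tau-1)$. We have $b_\lambda\circ(\theta-1)=(\theta_{J_\lambda}-1)\circ b_\lambda=0$. So right exactness gives $F(\bar A\otimes E)=\Psi(E)$. A morphism $\bar A\otimes E\to\bar A\otimes E'$ lifts to $A$ after composition with a surjection onto $E$ in $\Repp(H)$. Hence \eqref{eq:free} also holds over $\bar A$.

\emph{Step 4. Passage to an open subscheme.} The scheme $\Gv\times\Gv/\Uv$ is open in $\Spec A$. Its intersection with $\Spec\bar A$ is
\[Y=\{(g,x\Uv):g\in x\Uv x^{-1}\}.\]
We have $o\in Y$ and $Y/H=\Uv/\Bv$.

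Let $M$ be a finitely generated equivariant $\bar A$-module that is locally free on $Y$. Choose a left resolution of $M$ by modules $\bar A\otimes E_n$. Its fiber at $o$ resolves the projective $\kk$-module $M|_o$. By \eqref{eq:free}, this fiber is $\gr$ of the complex $\Psi(E_\bullet)$. The filtration on each term is finite. Therefore $\Psi(E_\bullet)$ is a resolution of $F(M)$, the object $F(M)$ lies in $\cW$, and $\gr F(M)=M|_o$. The last identification is natural, because any map $\bar A\otimes E\to M$ can be included in such a resolution.

A morphism in $\cW$ that is invertible on $\gr$ is invertible. So $F$ inverts every morphism between such modules that is invertible on $Y$. Now $\Coh^H(Y)$ is the Serre quotient of the category of finitely generated equivariant $\bar A$-modules by those vanishing on $Y$. Hence $F$ descends to $\Vect_B$ and satisfies (2). It is exact because $\gr\circ F$ is.

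For (1), convolve the resolution $\Psi(E_\bullet)\to F(M)$ with $\Psi(V\otimes\kk_\lambda)$. The result is exact, as one sees on $\gr$, and by \eqref{eq:free} it computes $F(M\otimes V\otimes\kk_\lambda)$. Property (3) holds for the bundles $\cO\otimes V\otimes\kk_\lambda$, and passes to their quotients by naturality.
\end{proof}

By (U) and Lemma \ref{lem:Xi}(3), the functor $\Xi\star F(-)$ extends to
\[\bF:\cC_B\to\cD_B.\]
It takes vector bundles to perverse sheaves, so it is right $t$-exact. By (U) again,
\begin{equation}\label{eq:linear}
\bF(\cA\otimes V\otimes\kk_\lambda)\cong\bF(\cA)\star Z(V)\star J_\lambda,\qquad\text{naturally in }\cA\in\cC_B.
\end{equation}

\section{Parahoric Casselman--Shalika Equivalence}

This section proves the following precise form of Theorem \ref{thm:intro}.

\begin{theorem}\label{thm:main}
The functor $\bF$ is an equivalence. For every $P$ there is an equivalence $\bF_P:\cC_P\to\cD_P$ such that:
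\begin{enumerate}
\item $\pi_P^\dagger\circ\bF_P\cong\bF\circ j_P$ and $\pi_{P\dagger}\circ\bF\cong\bF_P\circ j_P^L$;
\item $\bF_P(\cO\otimes M)\cong\pi_{P*}\bF(\cO(\zeta)\otimes M)$, naturally in $M\in\Repp(\Pv)$;
\item $\bF_G$ is $t$-exact, and restricts to $\Phi\circ\cS$ on $\Rep(\Gv)$.
\end{enumerate}
\end{theorem}

\subsection{Parabolics of Semisimple Rank One}

Fix $\alpha\in\Sigma$, and put $s=s_\alpha$ and $y=st_\zeta$.

\begin{lemma}\label{lem:kill}
For $N\in\Rep(\Pv_\alpha)$, we have $\pi_{\alpha*}\bF(\cO\otimes N)=0$.
\end{lemma}
\begin{proof}
Suppose first that $N=V\otimes\kk_\nu$ with $\langle\nu,\alpha^\vee\rangle=0$. By centrality and Lemmas \ref{lem:rankone}(1) and \ref{lem:Xi}(1),
\[\Xi\star Z(V)\star J_\nu\star\IC_s\cong\Xi\star\IC_s\star Z(V)\star J_\nu=0.\]
By (C4), this is the claim. In general, resolve $N$ by such modules, and let $N_n$ be the $n$-th syzygy. Then $\pi_{\alpha*}\bF(\cO\otimes N)\cong\pi_{\alpha*}\bF(\cO\otimes N_n)[n]$. This lies in $\pD^{\leq1-n}$ for every $n$, so it is zero.
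\end{proof}

Let $N=N_\alpha(\zeta-\alpha)$, the standard representation of rank two. There is an exact sequence
\begin{equation}\label{eq:N}
0\to\cO(\zeta-\alpha)\to\cO\otimes N\to\cO(\zeta)\to0.
\end{equation}
The endomorphism $\tau-1$ of $\cO\otimes N$ factors through a map $x_\alpha:\cO(\zeta)\to\cO(\zeta-\alpha)$. This map is multiplication by a coordinate on $\Uv/\Uv_{P_\alpha}\cong\G_a$. So we also have an exact sequence
\begin{equation}\label{eq:x}
0\to\cO(\zeta)\xrightarrow{x_\alpha}\cO(\zeta-\alpha)\to j_\alpha\cO\to0.
\end{equation}

\begin{proposition}\label{prop:key}
For every $\cM\in\Coh^{\Pv_\alpha}(\Uv_{P_\alpha})$, the complex $\bF(j_\alpha\cM)$ is $P_\alpha$-smooth.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:rankone}(3), $F(x_\alpha)=rc$ for some $r\in\kk$. We claim that $r$ is a unit.

Suppose that $r$ lies in a maximal ideal $\mathfrak m$. Apply $F$ to \eqref{eq:N}, and extend scalars to $\kk/\mathfrak m$. We obtain an extension $\cE$ of $J_\zeta$ by $J_{\zeta-\alpha}$ over this field. By Proposition \ref{prop:F}(3), $\theta_\cE-1$ factors through $rc=0$. So $\cE$ is $\hat I$-equivariant, and the extension splits by Lemma \ref{lem:rankone}(3). But $\pi_{\alpha*}(\Xi\star\cE)=0$ by Lemma \ref{lem:kill}, whereas $\pi_{\alpha*}(\Xi\star J_\zeta)\neq0$ by \eqref{eq:clean}. This contradiction proves the claim.

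By \eqref{eq:x}, $\bF(j_\alpha\cO)$ is therefore the cone of $\Xi\star c$. The first factor of $c$ becomes invertible after convolution with $\Xi$, since $\Xi\star\IC_s=0$. The second has cone $\nabla_y\star\IC_s$. Thus $\bF(j_\alpha\cO)\cong\Xi\star\nabla_y\star\IC_s$. For $\langle\nu,\alpha^\vee\rangle=0$, it follows from \eqref{eq:linear} that
\[\bF(j_\alpha(\cO\otimes V\otimes\kk_\nu))\cong\Xi\star\nabla_y\star Z(V)\star J_\nu\star\IC_s.\]
This is $P_\alpha$-smooth by (C4).

Resolve a general $\cM$ by such bundles. The functor $\bF j_\alpha$ is right $t$-exact, so each perverse cohomology sheaf of $\bF(j_\alpha\cM)$ is computed by a finite part of the resolution. The proposition follows.
\end{proof}

\subsection{The Full Affine Flag Variety}

\begin{proposition}\label{prop:ff}
The functor $\bF$ is fully faithful.
\end{proposition}
\begin{proof}
Let $\mathcal T\subset\cC_B$ be the thick subcategory of objects $\cA$ for which
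\[R\Hom(\cO,\cA)\to R\Hom(\Xi,\bF\cA)\]
is an isomorphism. By \eqref{eq:linear} and Lemma \ref{lem:gen}(1), it is enough to show that $\cO(\mu)\in\mathcal T$ for all $\mu$. For dominant $\mu$, this follows from Lemmas \ref{lem:gen}(2) and \ref{lem:Xi}(4).

The category $\mathcal T$ also contains $j_\alpha(\cO\otimes N')$ for every $N'\in\Repp(\Pv_\alpha)$, because both sides vanish. The left side vanishes by \eqref{eq:minusone}. The right side vanishes by Proposition \ref{prop:key} and Lemma \ref{lem:Xi}(1).

Now suppose that $\langle\mu,\alpha^\vee\rangle=-n<0$. Tensor \eqref{eq:x} with $N_\alpha(\mu-\zeta+\alpha)$, which has rank $n$. The first term is then filtered by $\cO(\mu+\alpha),\dots,\cO(\mu+n\alpha)$. The second is filtered by $\cO(\mu),\dots,\cO(\mu+(n-1)\alpha)$, and the third lies in $\mathcal T$.

So $\cO(\mu)\in\mathcal T$ provided that $\cO(\mu+m\alpha)\in\mathcal T$ for $1\leq m\leq n$. For $m<n$ these weights are shorter than $\mu$. The last one is $s_\alpha\mu\succ\mu$. We conclude by induction on the norm, and by descending induction on $\preceq$ within each $W_f$-orbit.
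\end{proof}

\subsection{Descent to Partial Affine Flag Varieties}

Fix $P$, and write $\pi$, $j$, $d$ for $\pi_P$, $j_P$, $d_P$.

\begin{lemma}\label{lem:perv}
For $\cM\in\Vect_P$, the complex $\bF(j\cM)$ is perverse and $P$-smooth.
\end{lemma}
\begin{proof}
Let $\alpha\in\Sigma_P$. Then $\Uv_P\subset\Uv_{P_\alpha}$, and $\zeta_P-\zeta_\alpha$ is a character of $\Pv_\alpha$. So $j\cM$ is the image of a coherent sheaf under $j_\alpha$. By Proposition \ref{prop:key} and Lemma \ref{lem:smooth}, $\bF(j\cM)$ is $P$-smooth. It lies in $\pD^{\leq0}$ because $\bF$ is right $t$-exact.

The embedding $\Uv_P\subset\Uv$ is regular of codimension $d$. So $j\cM$ has a resolution of length $d$ by equivariant vector bundles. Lemma \ref{lem:Xi}(5) then gives $\pi_*\bF(j\cM)\in\pD^{\geq-d}$.

Suppose that the lowest nonzero perverse cohomology sheaf of $\bF(j\cM)$ is $\pi^\dagger\cG$, in degree $m$. By \eqref{eq:unit} and the amplitude of $\pi_*$, we have ${}^pH^{m-d}(\pi_*\bF(j\cM))\cong\cG\neq0$. Hence $m\geq0$.
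\end{proof}

Since $\pi^\dagger$ is exact and fully faithful on perverse sheaves, the formula $\pi^\dagger\bF_P(\cM)=\bF(j\cM)$ defines an exact functor from $\Vect_P$ to perverse sheaves on $\Fl_P$. Its values lie in $\cD_P$, because $\pi^\dagger$ is conservative and commutes with averaging. By (U), it extends to
\[\bF_P:\cC_P\to\cD_P,\qquad\text{with}\qquad\pi^\dagger\bF_P\cong\bF j.\]
Applying $\bF$ to the unit $\cA\to jj^L\cA$ and using adjunction, we get a natural map
\[\beta_\cA:\pi_\dagger\bF(\cA)\to\bF_P(j^L\cA).\]

\begin{lemma}\label{lem:beta}
The map $\beta_\cA$ is an isomorphism for every $\cA\in\cC_B$.
\end{lemma}
\begin{proof}
For $\cA=\cO\otimes N$ with $N\in\cN_P$, both sides vanish, by Lemma \ref{lem:kill} and \eqref{eq:jL}. By Lemmas \ref{lem:gen} and \ref{lem:dem}, we may therefore take $\cA=\cO(\zeta_P)\otimes M$ with $M\in\Repp(\Pv)$. Then $j^L\cA=\cO\otimes M$. The ring $\kk$ is a finite product of domains, so we may also assume that it is a domain.

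\emph{Step 1. The source is perverse and torsion free.} Lemmas \ref{lem:dem} and \ref{lem:kill} give an isomorphism, natural in $M$,
\begin{equation}\label{eq:shift}
\pi_\dagger\bF(\cA)\cong\pi_*\bF(\cO(\zeta)\otimes M).
\end{equation}
The left side lies in $\pD^{\leq0}$, by the amplitude of $\pi_*$. By Lemma \ref{lem:Xi}(5), the right side lies in $\pD^{\geq0}$, and still does after applying $\otimes^L\kk/f$ for $0\neq f\in\kk$. So $\pi_\dagger\bF(\cA)$ is perverse, and multiplication by $f$ is injective on it.

\emph{Step 2. The map is surjective.} The unit $\cA\to j(\cO\otimes M)$ is surjective. Since $\bF$ is right $t$-exact, it induces a surjection of perverse sheaves. This surjection factors through $\pi^\dagger\beta_\cA$. Hence $\beta_\cA$ is surjective. Let $\cK$ be its kernel.

\emph{Step 3. The kernel is torsion.} Extend scalars to the fraction field of $\kk$, and compute in the Grothendieck group of $\cD_B$. Write $e^\mu=[\Xi\star J_\mu]$. By Proposition \ref{prop:F}(2), the class of $\bF(\cB)$ is the character of the derived fiber of $\cB$ at $1$. The Koszul complex and the Weyl denominator formula give
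\[[\bF j(\cO\otimes M)]=e^{\zeta_P}\operatorname{ch}M\prod_{\gamma}(1-e^\gamma)=\sum_{w\in W_P}(-1)^{\ell(w)}\,w\big(e^{\zeta_P}\operatorname{ch}M\big),\]
where $\gamma$ runs over the positive coroots of $L$.

On the other hand, by (C4), $\pi^\dagger\pi_\dagger$ acts as right multiplication by $\sum_{w\in W_P}(-1)^{\ell(w)}[\Delta_w]$. By (C2) and Lemma \ref{lem:Xi}(2), we have $e^\mu\cdot[\Delta_w]=e^{w^{-1}\mu}$ for $w\in W_f$. So $\pi^\dagger\pi_\dagger\bF(\cA)$ has the same class as $\bF j(\cO\otimes M)$. Thus the perverse sheaf $\pi^\dagger\cK$ has class zero, and vanishes over the fraction field (\S\ref{ss:kir}).

It follows that $\cK$ is killed by a nonzero element of $\kk$. By Step 1, $\cK=0$.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Property (1) holds by construction and Lemma \ref{lem:beta}. Property (2) then follows from \eqref{eq:jL} and \eqref{eq:shift}.

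For $\cA\in\cC_B$ and $\cB\in\cC_P$, consider the composition
\[R\Hom(j^L\cA,\cB)\to R\Hom(\bF_Pj^L\cA,\bF_P\cB)\xrightarrow{\beta^*}R\Hom(\pi_\dagger\bF\cA,\bF_P\cB).\]
By adjunction it is the map $R\Hom(\cA,j\cB)\to R\Hom(\bF\cA,\bF j\cB)$, which is invertible by Proposition \ref{prop:ff}. The objects $j^L\cA$ generate $\cC_P$, by \eqref{eq:jL} and Lemma \ref{lem:gen}(1). So $\bF_P$ is fully faithful.

The categories $\cC_P$ are idempotent complete, so the images of $\bF$ and $\bF_P$ are thick. The image of $\bF$ contains every $\Xi\star J_\lambda$. By (1) for $P_\alpha$, it is stable under $\pi_\alpha^*\pi_{\alpha*}$. By (C4) and (C2), it is therefore stable under right convolution with $\Delta_{s_\alpha}$ and $\nabla_{s_\alpha}$.

Every coset $W_fx$ contains an element $t_\lambda v$ with $\lambda$ antidominant and $v\in W_f$. By (C1), $\Delta_{t_\lambda v}$ is obtained from $\Delta_{t_\lambda}=J_\lambda$ by a sequence of such convolutions. So the image of $\bF$ contains every $\Xi\star\Delta_x$. By (1), the image of $\bF_P$ then contains every $\pi_*(\Xi\star\Delta_x)$. Lemma \ref{lem:Xi}(2) shows that both functors are equivalences.

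Finally take $P=G$. By (2), \eqref{eq:clean} and Theorem \ref{thm:Z}(1),
\[\bF_G(V)\cong\pi_{G*}(\Xi\star J_\zeta\star Z(V))\cong\Phi(\cS(V)),\]
naturally in $V\in\Repp(\Gv)$. By (U), $\bF_G$ is the extension of $\Phi\circ\cS$ to $D^b\Rep(\Gv)$. It is $t$-exact because $\Phi$ is. This proves (3).
\end{proof}

In particular $\Phi\circ\cS$, and hence $\Phi$, is an equivalence of abelian categories. This recovers the main theorem of \cite{Sa}.

\subsection{Arbitrary Reductive Groups}\label{ss:general}

We now drop the assumption that $\zeta$ exists. Let $\check\rho$ be the coweight of the adjoint group that pairs to $1$ with every simple root. Following \cite{CvdHS}, we define $D^b_{\IW}(\Fl_P,\kk)$ using the group $z^{-\check\rho}I_uz^{\check\rho}\subset\cL G$, the transported character, and the conjugation action of $\G_m$ through $\check\rho$. When $\zeta$ exists, translation by $z^\zeta$ identifies this category with $\cD_P$.

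\begin{proof}[Proof of Theorem \ref{thm:intro}]
Let $G'$ be the quotient of $G\times T$ by the antidiagonal copy of the center of $G$. It has connected center, so it admits a coweight $\zeta$. The quotient $C=G'/G$ is a torus. Let $P'\subset G'$ be the parabolic corresponding to $P$.

There is a locally constant degree map $\Fl_{P'}\to X_*(C)$, whose fiber over $0$ is $\Fl_P$ as a reduced ind-variety. The group $I'_u$ is the product of $I_u$ and a central pro-unipotent group that acts trivially, so both groups define the same Kirillov categories. Hence translation by $z^\zeta$ identifies $D^b_{\IW}(\Fl_P,\kk)$ with the summand of $\cD_{P'}$ supported in degree $\deg\zeta$.

Dually, $\Pv$ is the quotient of $\Pv'$ by the central torus $\check C$, and the two have the same unipotent radical. So $\cC_P$ is the summand of $\cC_{P'}$ of $\check C$-weight $0$. By Theorem \ref{thm:main}(2), $\bF_{P'}$ sends the summand of weight $\gamma$ to the summand of degree $\gamma+\deg\zeta$. Its restriction to weight $0$ is the required equivalence.
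\end{proof}

\section{Cohomology of Partial Springer Resolutions}

We now prove Theorem \ref{thm:van}. Thus $G$ is adjoint, and $\kk$ is algebraically closed of good characteristic. We move $\bF_P(\cO)$ to another partial affine flag variety, where it becomes one of the objects of Lemma \ref{lem:clean}.

\subsection{A Minimal Cell}

Let $W$ act on $\Lambda_{\mathbb R}$, with $t_\mu$ acting as translation by $\mu$. The base alcove $\mathbf a$ is then the set where every positive root takes values in $(-1,0)$. A parahoric $Q\supset I$ corresponds to a facet $\mathbf f_Q\subset\overline{\mathbf a}$. The cell of a coset $vW_Q$ is relevant exactly when $v\mathbf f_Q$ lies in the open dominant chamber.

Put $\rho_L=\gamma_P/2$. It lies in the affine subspace $\mathbb E=\zeta+\Lambda_{\mathbb R}^{W_P}$. Choose a facet that is open in $\mathbb E$ and has $\rho_L$ in its closure, and write it as $v_0\mathbf f_Q$. Then $v_0W_Qv_0^{-1}=t_\zeta W_Pt_{-\zeta}$. No root vanishes identically on $\mathbb E$, so $W_fv_0W_Q$ contains exactly one relevant coset. Let $w$ be the minimal element of that coset.

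\begin{lemma}\label{lem:min}
The cell of $w$ in $\Fl_Q$ is the only relevant cell in its closure.
\end{lemma}
\begin{proof}
Put $\xi=v_0^{-1}\rho_L\in\overline{\mathbf f}_Q$, and let $v\leq w$ index a relevant cell. A downward step in the Bruhat order reflects an alcove in a wall separating it from $\mathbf a$, so it does not increase distances to $0$. Hence $|v\xi|\leq|w\xi|=|\rho_L|$. With $\mu=v_0v^{-1}(0)\in\Lambda$, this says $|\rho_L-\mu|\leq|\rho_L|$.

By relevance, no wall containing $v\mathbf f_Q$ passes through $0$. So no wall containing $\mathbb E$ passes through $\mu$. Thus $\rho_L-\mu$ pairs to a nonzero integer with every root of $L$. The shortest vectors with this property are the $u\rho_L$ with $u\in W_P$.

Therefore $\mu=\rho_L-u\rho_L=t_\zeta ut_{-\zeta}(0)$ for some $u\in W_P$. Since $t_\zeta ut_{-\zeta}\in v_0W_Qv_0^{-1}$, we get $v\in W_fv_0W_Q$. So $v$ and $w$ index the same cell.
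\end{proof}

\subsection{Vanishing}

\begin{proof}[Proof of Theorem \ref{thm:van}]
A Springer isomorphism \cite[\S6.20]{Hu} restricts to a $\Pv$-equivariant isomorphism $\Uv_P\cong\operatorname{Lie}\Uv_P$. Indeed, both sides are the locus contracted to the base point by a cocharacter defining $\Pv$. Put $\Gamma=R\Gamma(\Gv\times^{\Pv}\Uv_P,\cO(\lambda))$. It suffices to prove that, for every Weyl module $V$,
\begin{equation}\label{eq:goal}
\Hom_{\Gv}(V,\Gamma[i])=\Hom_{\cC_P}(\cO\otimes V,\cO(\lambda)[i])=0\qquad(i>0).
\end{equation}
Indeed, the case $i=1$ gives $\Ext^1_{\Gv}(V,H^0\Gamma)=0$. So $H^0\Gamma$ has a good filtration, and all its higher $\Ext$ groups from Weyl modules vanish. Then $R\Hom(V,\tau^{\geq1}\Gamma)=0$ for all $V$, which forces $\tau^{\geq1}\Gamma=0$.

\emph{Step 1. The Borel case.} For $P=B$, the theorem is \cite[Theorems 2 and 7]{KLT}. So $\Hom(\Xi\star Z(V),\Xi\star J_\mu[i])=0$ for $\mu$ dominant and $i>0$. Every $\Xi\star\nabla_v$ is obtained from such a $\Xi\star J_\mu$ by right convolution with objects $\nabla_{s_\alpha}^{\pm1}$. These convolutions fix $\Xi\star Z(V)$. Hence
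\begin{equation}\label{eq:borel}
\Hom(\Xi\star Z(V),\Xi\star\cG[i])=0\qquad(i>0)
\end{equation}
for every iterated extension $\cG$ of objects $\nabla_v[n]$ with $n\geq0$. This class of objects contains the dualizing complex $\omega$ of $Q/I$. It contains $\IC_s\star\nabla_s\cong\IC_s[1]$, and hence $\nabla_s\star\nabla_s$, by (C2). So it is closed under convolution, by (C1).

\emph{Step 2. Change of parahoric.} Let $\nu$ be a dominant character of $\Pv$, and let $x$ be the minimal element of $t_{-\zeta-\nu}v_0W_Q$. Then $xW_Q=W_Px$, so $PxQ/Q$ and $Qx^{-1}P/P$ are single cells. Thus $\pi_{Q*}\Delta_x$ is $P$-equivariant and $\pi_{P*}\nabla_{x^{-1}}$ is $Q$-equivariant. By (C1), convolution with these objects gives inverse equivalences between $\cD_P$ and $\cD_Q$. The first one, $\Theta$, satisfies
\[\Theta(\pi_{P*}\cF)\cong\pi_{Q*}(\cF\star\Delta_x).\]
It is left $t$-exact by Artin's theorem.

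Choose $\nu$ so large that every positive root outside $L$ is negative on $x\mathbf a$. Then no wall separates $\mathbf a$ from both $x\mathbf a$ and $\mathbf a+\lambda$. So $\ell(x^{-1}t_\lambda)=\ell(x)+\ell(t_\lambda)$. The translation $t'=x^{-1}t_\lambda x$ has the same length as $t_\lambda$, and it centralizes $W_Q$. By (C1),
\[J_\lambda\star\Delta_x\cong\Delta_x\star\nabla_{t'}.\]

\emph{Step 3. The image of a line bundle.} By Theorem \ref{thm:main}(2),
\[\cE:=\Theta\bF_P(\cO(\nu))\cong\Xi\star\nabla_{t_{\zeta+\nu}}\star\pi_{Q*}\Delta_x.\]
The first expression lies in $\pD^{\geq0}$. The second lies in $\pD^{\leq0}$, by (C3) and Lemma \ref{lem:Xi}(3). So $\cE$ is perverse. By (C2), its class is $\pm[\pi_{Q*}\Delta_w^{\IW}]$. By \S\ref{ss:kir}, its support is the closure of the cell of $w$, and it restricts to the generator on that cell. Lemmas \ref{lem:min} and \ref{lem:clean} now give
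\begin{equation}\label{eq:E}
\cE\cong\pi_{Q*}(\Xi\star\Delta_w)\cong\pi_{Q*}(\Xi\star\nabla_w).
\end{equation}

\emph{Step 4. Conclusion.} If $\pi_{Q*}\cG$ is $Q$-equivariant, then $\pi_{Q*}(\cF\star\cG)$ depends only on $\pi_{Q*}\cF$. This applies to $\cG=\nabla_{t'}$, since $Qt'Q/Q$ is a single cell. It also applies to $\cG=Z(V)$, since $\pi_Q^\dagger\pi_{Q*}Z(V)\cong\kk_{Q/I}[d_Q]\star Z(V)$ is perverse and $Q$-equivariant by Theorem \ref{thm:Z}. So Step 2 and \eqref{eq:E} give
\[\Theta\bF_P(\cO(\nu)\otimes V)\cong\pi_{Q*}(\Xi\star Z(V)\star\Delta_w),\qquad\Theta\bF_P(\cO(\nu+\lambda))\cong\pi_{Q*}(\Xi\star\nabla_w\star\nabla_{t'}).\]
The functor $\Theta\bF_P$ is fully faithful, and $\pi_Q^!\pi_{Q*}\cong(-)\star\omega$. So the group in \eqref{eq:goal} equals
\[\Hom\big(\Xi\star Z(V),\ \Xi\star\nabla_w\star\nabla_{t'}\star\omega\star\nabla_{w^{-1}}[i]\big).\]
This vanishes for $i>0$ by \eqref{eq:borel}.
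\end{proof}

\end{document}
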